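\documentclass{amsart}
\usepackage{amsmath, amssymb}
\usepackage[mathscr]{eucal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\p}{\partial}
\newcommand{\lb}{[\![}
\newcommand{\rb}{]\!]}
\newcommand{\lp}{(\!(}
\newcommand{\rp}{)\!)}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sS}{\mathscr{S}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\EM}{EM}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}

\title{Quantum exponents: the dimension bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

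\begin{abstract}
We study the formal solutions at $u = 0$ of the Dubrovin connection of a complex projective manifold $X$, at the generic point of big quantum cohomology. We prove that their exponents are at least $-\frac12 \dim X$. This is the \emph{dimension bound for atoms} predicted by Kontsevich. The proof uses a $p$-adic \emph{Frobenius structure} extracted from quantum $K$-theory. As an application, every smooth Fano complete intersection of dimension at least three whose index is smaller than its largest degree is irrational.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Quantum cohomology became a tool in birational geometry through Iritani's blow-up formula \cite{Ir} and the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}. The Dubrovin connection splits into summands, and the summands of a rational $n$-fold come from manifolds of dimension at most $n - 2$. For $n \le 4$ these manifolds can be classified. For larger $n$ one needs to recognize from a summand itself that it cannot live on a manifold of small dimension.

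\subsection{Exponents of the Dubrovin connection}

Let $X$ be a complex projective manifold of dimension $n$. Let $H = H^{ev}(X, \Q)$, with a homogeneous basis $\phi_1, \ldots, \phi_N$, and put $x = \sum x_i \phi_i$. Let $\Lambda = \Q\lb Q^\beta, x \rb$, where $\beta$ runs over the numerical classes of effective curves. Let $\K$ be an algebraic closure of the fraction field of $\Lambda$.

Denote by $G$ the operator equal to $k$ on $H^{2k}(X)$. Denote by $U = U_x$ the big quantum product with the Euler field $c_1 + (1 - G)x$, where $c_1 = c_1(X)$. In the direction $\theta = u\p_u$ the \emph{Dubrovin connection} is
$$
\nabla = \theta + G - \frac{n}{2} - \frac{U}{u}.
$$
Let $\lambda \in \K$ be an eigenvalue of $U$. We call $\alpha \in \K$ an \emph{exponent} at $\lambda$ if $\nabla$ has a formal solution
\begin{equation} \label{e:sol}
e^{-\lambda/u}\, u^{\alpha} \sum_{j \ge 0} s_j(\log u)\, u^j, \qquad s_0 \ne 0,
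\end{equation}
where the $s_j$ are polynomials of bounded degree with values in $H \otimes \K$. The \emph{dimension} of the summand attached to $\lambda$ is
$$
\delta_\lambda = \sup\, \{ -2\alpha : \text{$\alpha$ is an exponent at $\lambda$} \}.
$$
The formal monodromy sees $\alpha$ only modulo $\Z$. The number $\delta_\lambda$ depends also on the lattice $H\lb u \rb$.

\subsection{Statement of results}

Kontsevich \cite{Ko} proposed to use exponents as a substitute for the Serre dimension of the expected pieces of the derived category. The proposal rests on the prediction that $\delta_\lambda \le n$. For surfaces this can be read off from the classification. We prove it in general.

\begin{theorem} \label{t:main}
Let $X$ be a complex projective manifold of dimension $n$. Then every exponent of $X$ is a rational number $\ge -n/2$. Thus
$$
\delta_\lambda \le n \qquad \text{for every eigenvalue $\lambda$ of $U$.}
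$$
\end{theorem}

The bound is sharp. If $X$ is not uniruled, the point class gives a solution with exponent $-n/2$. The theorem concerns the generic point, where atoms are defined. We make no claim at special values of $(Q, x)$.

Now let $X$ be a smooth Fano complete intersection of dimension $n \ge 3$ in a projective space, with index $r$ and largest degree $d \ge 2$. By Kuznetsov--Perry \cite{KP}, the upper Serre dimension of its residual category is
$$
\sigma(X) = n - 2r/d.
$$
Carazolli, Cavenaghi, Katzarkov, Kontsevich and Martins \cite{CCKKM} ask whether a very general $X$ with $\sigma(X) > n - 2$ is irrational, and in which cases this holds for every smooth member. It holds in all cases.

\begin{theorem} \label{t:ci}
Let $X$ be any smooth Fano complete intersection of dimension $n \ge 3$ with $r < d$. Then $X$ is not birationally ruled. In particular it is irrational. If $2r < d$, then $X \times P^1$ is irrational too.
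\end{theorem}

Earlier results for every smooth member include cubic and quartic threefolds \cite{CG, IM}, hypersurfaces of index one \cite{dF}, and complete intersections of index one and small codimension \cite{Zh}. Degeneration methods, as in \cite{Sch}, reach much lower degrees but treat very general members. The Dubrovin connection is used in \cite{Cai, CHL, CCKKM} in dimensions three and four.

Here is a sketch of the proof of Theorem \ref{t:main}. For a large prime $p$ we move the point $x$ slightly and construct a $p$-integral isomorphism between $\nabla$ and its Frobenius pull-back, up to high order (Proposition \ref{p:frob}). Such Frobenius structures were conjectured for Fano manifolds by Bai--Pomerleano--Seidel \cite{BPS}. The link between roots of unity in quantum $K$-theory and the quantum connection modulo $p$ appears in \cite{KS, BL}. Our construction is based on the adelic characterization of Givental and Tonita \cite{GT, Gi3}.

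Frobenius multiplies $\alpha + n/2$ by $p$. So an exponent below $-n/2$ yields a $p$-adic solution whose order is far below that of any formal solution. In \S \ref{s:index} we rule this out by estimating one determinant in two ways. The argument is a finite version of the index and transfer theorems for $p$-adic differential equations (cf.~\cite{Ke}). Theorem \ref{t:ci} is deduced in \S \ref{s:ci}.

\section{Formal structure of the Dubrovin connection}

In this section we collect the facts in characteristic zero that we need. We write $z^\gamma$ for the monomials in $(Q, x)$, and $z \mapsto z^p$ for the substitution $z^\gamma \mapsto z^{p\gamma}$.

\subsection{The fundamental solution}

Let $\tau \in H \otimes \Lambda$ have constant term in $H^{\ge 4}(X)$. Put
$$
S_\tau(u)\, a = a + \sum_{\beta, k, i} \frac{Q^\beta}{k!}\, \phi^i \Big\langle a, \tau^{\otimes k}, \frac{\phi_i}{u - \psi} \Big\rangle_{0, k + 2, \beta}.
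$$
By the dimension axiom, the coefficient of each $z^\gamma$ is a polynomial in $1/u$. We have $S_\tau|_{Q = 0} = e^{\tau/u}$ and the standard equations
\begin{equation} \label{e:S}
\begin{split}
u \p_{x_i} S_x &= S_x \circ (\phi_i *), \\
(\theta + G - c_1/u) \circ S_\tau &= S_\tau \circ (\theta + G - U_\tau/u).
\end{split}
\end{equation}
Give \emph{weight} $k$ to $H^{2k}(X)$, weight $1$ to $u$ and to each $x_i \phi_i$, and weight $c_1.\beta$ to $Q^\beta$. Then $S_x$ is homogeneous of weight zero.

\begin{lemma} \label{l:scale}
Let $h$ be a formal variable, let $u = ph$, and let $\cc = 1 + O(h)$ be a scalar power series. Let $\mathscr{H}_+$ be the module of $H$-valued power series in $h$ and $z$. Then
$$
S_\tau(\cc u)\, \mathscr{H}_+ = \cc^{-G} \cc^{c_1/u} S_\tau(u)\, \mathscr{H}_+.
$$
\end{lemma}

\begin{proof}
Let $R_s = S_\tau(\cc^s u)^{-1} \cc^{-sG} \cc^{s c_1/u} S_\tau(u)$. Its coefficients are polynomials in $s$, and $R_0 = 1$. By \eqref{e:S},
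$$
\p_s R_s = \log \cc \cdot \big(U_\tau/(\cc^s u) - G\big) R_s.
$$
Since $(\log \cc)/u$ is regular at $h = 0$, so are $R_s$ and $R_s^{-1}$.
\end{proof}

\subsection{Flat functionals and the indicial polynomial} \label{ss:ind}

Fix an eigenvalue $\lambda$ and put
$$
\nabla_\lambda = \theta + G - (U - \lambda)/u.
$$
Let $\alpha$ be an exponent at $\lambda$ and let $a = \alpha + n/2$. Replace $u^j$ by $(-u)^j$ in \eqref{e:sol} and take the Poincar\'e pairing with the result. For this pairing $U$ is self-adjoint and $G - n/2$ is skew-adjoint. After collecting the powers of $\log u$, we get a Jordan block $\ba$ of some size $m$ with eigenvalue $a$, and a series
\begin{equation} \label{e:ell}
\ell = \sum_{j \ge 0} \ell_j u^j, \qquad \ell_0 \ne 0, \qquad \theta \circ \ell = \ell \circ (\nabla_\lambda - \ba),
\end{equation}
where $\ell_j \in (H \otimes \K^m)^\vee$. Theorem \ref{t:main} says that $a \in \Q_{\ge 0}$.

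For $e \in H \otimes \K\lb u \rb$, let $w_0(e), \ldots, w_N(e)$ be the signed maximal minors of the matrix $(e, \nabla_\lambda e, \ldots, \nabla_\lambda^N e)$. Thus $\sum w_k(e) \nabla_\lambda^k e = 0$. Let $o_k$ be the minimum of $\ord_u w_k(e)$ over all $e$. We have $o_N < \infty$ by the cyclic vector lemma. Call $e$ \emph{general} if it attains all these minima. This is a nonempty Zariski open condition on a finite jet of $e$, so there are general elements in $H[u]$. Put
$$
o = \min\nolimits_k o_k, \qquad \rho = \max \{ k : o_k = o \}, \qquad \iota = o_N - o.
$$
By the theory of the Newton polygon \cite[Ch.~3]{PS}, $\rho$ is the rank of the regular singular part of $\nabla_\lambda$ and $\iota$ is the sum of its slopes. All slopes are $\le 1$, since $u\nabla_\lambda$ preserves a lattice. Hence
\begin{equation} \label{e:irr}
\iota \le N - \rho.
\end{equation}

\begin{lemma} \label{l:b}
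There is a monic $b \in \overline{\Q}[s]$ of degree $\rho$ such that, for every $e$, the coefficient of $u^o$ in $\sum_k w_k(e) s^k$ is a scalar multiple of $b(s)$.
\end{lemma}

\begin{proof}
For general $e$ this coefficient is the indicial polynomial. Each of its roots is congruent modulo $\Z$ to an eigenvalue $\varrho$ of $\nabla_\lambda$ on $H \otimes \K\lp u \rp$. The generalized eigenspace of $\varrho$ is finite dimensional.

Let $\p$ be a logarithmic derivation in $Q$ or a derivation $\p_{x_i}$, extended to $\K$. By flatness it lifts to an operator commuting with $\nabla_\lambda$. This operator preserves the generalized eigenspace, and taking traces gives $\p \varrho = 0$. So $\varrho \in \overline{\Q}$.

The monic indicial polynomial is thus a regular function of a general jet with countably many values. Since $\K$ is uncountable, it is constant. The statement for all $e$ follows by density.
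\end{proof}

Note that $a$ is congruent modulo $\Z$ to a root of $b$. So $a \in \overline{\Q}$.

\section{From quantum $K$-theory to Frobenius structures} \label{s:frob}

Fix an \emph{order} $|\gamma| \in \Z_{\ge 0}$ on monomials, given by an ample class and by positive integers $|x_i|$. Congruence modulo $z^K$ means equality in all orders $< K$. For a large prime $p$, let $H_p$ be the $\Z_p$-span of the $\phi_i$, and put $\epsilon = (p - 1)!$. This section is devoted to the following statement.

\begin{proposition} \label{p:frob}
Fix $K$. For every sufficiently large prime $p$ there are $\tilde x \in H \otimes \Lambda$, $g \in \Mat_N(\Q[u]\lb z \rb)$ and $\Phi \in GL_N(\Z_p[u^{\pm 1}]\lb z \rb)$ with the following properties.
\begin{itemize}
\item[(1)] $\tilde x \equiv x$ and $g \equiv 1$ modulo $z^K$.
\item[(2)] $\Phi|_{z = 0} = (\epsilon u^{p - 1})^{-G}\, \Gamma^{-1}$, where $\Gamma = 1 + \sum_{k \ge 1} \Gamma_k u^{-k}$ and $\Gamma_k \in H_p$ has degree $2k$.
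\item[(3)] Modulo $z^{Kp}$ we have
$$
\Phi \circ g^{-1} \Big( \theta + G - \frac{U_{\tilde x}}{u} \Big) g \equiv \Big( \theta + pG - \frac{U_x(z^p)}{\epsilon u^p} \Big) \circ \Phi.
$$
\end{itemize}
\end{proposition}

\subsection{The adelic characterization}

Identify $K^0(X) \otimes \Q$ with $H$ by the Chern character. For large $p$ this identifies $K^0(X) \otimes \Z_p$ with $H_p$. The Adams operations act on $\Lambda$ by $z \mapsto z^m$. For an input $t = \sum_{\gamma \ne 0} t_\gamma(q) z^\gamma$ with $t_\gamma \in H[q]$, the permutation-equivariant $J$-function is
$$
\mathscr{J}(t) = 1 - q + t + \sum_{\beta, k, i} Q^\beta \phi^i \Big\langle \frac{\phi_i}{1 - qL}, t(L), \ldots, t(L) \Big\rangle^{S_k}_{0, k + 1, \beta}.
$$
Here $\phi^i$ is the dual basis for the pairing $\chi(a \otimes b)$. The correlator is the Euler characteristic of the $S_k$-invariant part of the cohomology, twisted by the virtual structure sheaf. Put
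$$
y = 1 - q, \qquad I_t = \mathscr{J}(t)/y.
$$
Each coefficient $(I_t)_\gamma$ is a rational function of $q$ whose finite poles are roots of unity. By definition,
\begin{equation} \label{e:t}
(I_t)_\gamma = t_\gamma/y + (\text{terms depending on $t$ in lower orders}).
\end{equation}

The Taylor coefficients of $\mathscr{J}(t)$ at $q = 0$ are polynomials in the coefficients of $t$. They are integral when $t$ is integral, being multiplicities in virtual representations of $S_k$. An integer-valued polynomial preserves $\Z_{(p)}$. Hence
\begin{equation} \label{e:int}
\text{$t$ is $p$-integral} \quad \Longrightarrow \quad (I_t)_\gamma \in H_p\big[q, (1 - q^m)^{-1} : m \ge 1\big].
\end{equation}

For a series $f(\xi)$, let $\EM_h(f)$ be the Euler--Maclaurin expansion of the product $\prod_{j \ge 0} f(\xi + jh)$. Explicitly,
\begin{equation} \label{e:EM}
\log \EM_h(f) = -\sum_{k \ge 0} \frac{B_k}{k!}\, h^{k - 1} \p_\xi^{k - 1} \log f,
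\end{equation}
normalized to vanish at $\xi = 0$. We write $\EM_h(f)(T_X)$ for its product over the Chern roots $\xi$ of $T_X$. Let
$$
\triangle = \EM_u \Big( \frac{\xi + u}{1 - e^{-\xi - u}} \Big)(T_X) = e^{-\tau_0/u} \triangle_0.
$$
Here $\tau_0 \in H^{\ge 4}(X)$, and $\triangle_0 \in H\lb u \rb$ equals $1$ plus terms of positive weight.

We use the following result. It is \cite[Theorem 1]{Gi3}, with all inputs equal, combined with the Coates--Givental description of the fake cone as stated in \cite[\S 5]{GT}.

\begin{theorem}[Givental, Tonita] \label{t:adelic}
\begin{itemize}
\item[(i)] Expand $I_t$ at $q = 1$ and put $q = e^{-u}$. Then $I_t = \triangle S_\tau v$ for some $\tau \in H \otimes \Lambda$ with constant term $\tau_0$ and some $v \in H\lb u, z \rb$.
\item[(ii)] At a primitive $m$-th root of unity $\zeta$, the expansion of $I_t$ lies in the span of the columns of $\triangle_\zeta\, \Psi^m(\triangle S_\tau)$ over the power series in $q - \zeta$ and $z$. Here $\Psi^m$ acts by $m^G$ on $H$, by $z \mapsto z^m$, and by $u \mapsto -\log q^{m^2}$. The class $\triangle_\zeta$ is regular and invertible at $\zeta$. Up to a scalar unit, it is the Euler--Maclaurin expansion of
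$$
\prod_\xi \prod_{j} \frac{1 - e^{-m\xi} q^{m^2 j}}{1 - e^{-\xi} q^j}.
$$
\end{itemize}
\end{theorem}

Starting the last product at $j = 0$ instead of $j = 1$ multiplies it by a scalar and by the class $\mathrm{td}(X)/\Psi^m \mathrm{td}(X)$. Our argument does not depend on this convention. For $m = p$ we start at $j = 1$ and allow an extra $p$-integral factor $\varkappa \in 1 + H^{> 0}(X)$.

The constant term of $v$ is $\triangle_0^{-1}$. So for $\gamma \ne 0$, part (i) gives
\begin{equation} \label{e:tau}
(I_t)_\gamma = \triangle_0 v_\gamma + \tau_\gamma/u + (\text{terms depending on $\tau, v$ in lower orders}).
\end{equation}
We use the weight filtration on Laurent series at $q = 1$, in which both $y$ and $u$ have weight $1$. By \eqref{e:t} and \eqref{e:tau}, we can choose the $t_\gamma$ with $|\gamma| < K$ so that
\begin{equation} \label{e:low}
\tau \equiv \tau_0 + x, \qquad v \equiv 1 + (\text{terms of positive weight}) \pmod{z^K}.
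\end{equation}
We fix this choice, which does not depend on $p$. Take $p$ so large that these $t_\gamma$, and $S_{\tau_0 + x}$ modulo $z^K$, are $p$-integral. For the rest of this section we work modulo $z^{Kp}$.

\subsection{The lattice at a $p$-th root of unity}

Let $\zeta$ be a primitive $p$-th root of unity. Put
$$
R = \Z_p\lb y \rb, \qquad [p] = 1 + q + \cdots + q^{p - 1}, \qquad R' = R\big[1/y, 1/[p]\big].
$$
The kernel of evaluation at $\zeta$ on $R$ is generated by $[p]$. So an element of $R'$ which is regular at $\zeta$ lies in $R[1/y]$.

\begin{lemma} \label{l:zeta}
There is a matrix $\sS$, invertible over $R'\lb z \rb$, with the following properties.
\begin{itemize}
\item[(a)] $\sS$ has weight $\ge 0$. Its part of weight zero is
$$
\Gamma\, (\epsilon u^{p - 1})^{G}\, S_x(z^p;\, p!\, u^p)\, (\epsilon u^{p - 1})^{-G},
$$
with $\Gamma$ as in Proposition \ref{p:frob}(2).
\item[(b)] The constant term $\sS_0$ has entries in $R[1/y]$.
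\item[(c)] If $t$ is $p$-integral and satisfies \eqref{e:low}, then $\sS^{-1} I_t$ has coefficients in $H_p \otimes R[1/y]$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $h = -\log q^p$ is a local parameter at $\zeta$. Put
$$
\varpi = \prod_{j = 1}^{p - 1} (1 - q^j), \qquad f(\xi) = \frac{\xi + h}{1 - e^{-\xi - h}} \prod_{j = 1}^{p - 1} \frac{1 - q^j}{1 - e^{-\xi} q^j}.
$$
Then $\cc = \varpi/p$ equals $1$ at $\zeta$. In the product $\triangle_\zeta \Psi^p(\triangle)$ the factors $1 - e^{-p\xi} q^{p^2 j}$ cancel. Up to a scalar unit, what remains is
$$
\varkappa\, \EM_h \Big( \frac{p(\xi + h)}{\prod_{j = 1}^{p} (1 - e^{-\xi} q^j)} \Big)(T_X) = \varkappa\, \cc^{c_1/h}\, \EM_h(f)(T_X).
$$
Write $S'(u) = S_{\tau_0 + x}(z^p; u)$. By \eqref{e:low} it equals $S_\tau(z^p; u)$ modulo $z^{Kp}$. Lemma \ref{l:scale} gives
$$
\cc^{c_1/h}\, p^G S'(ph)\, \mathscr{H}_+ = \varpi^G S'(\varpi h)\, \mathscr{H}_+.
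$$
So the lattice in Theorem \ref{t:adelic}(ii) is spanned by the columns of
\begin{equation} \label{e:lattice}
\varkappa\, \EM_h(f)(T_X)\, \varpi^G S'(\varpi h)\, \varpi^{-G}.
\end{equation}

Next we approximate \eqref{e:lattice} over $R'$. For $0 < j < p$, the quotient $(1 - q^j)/y$ is a unit of $R$. Expand $\log f$ as a power series in $\xi/y$ and $h/y$. Its coefficients of total degree $\le p - 2$ then lie in $R$. By \eqref{e:EM} the same holds for $(h/y) \log \EM_h(f)$, because $B_k/k! \in \Z_p$ for $k \le p - 2$. Discard the terms of higher degree in the latter series. Then replace $h$ everywhere in \eqref{e:lattice} by
$$
\sum_{k = 1}^{p - 1} (1 - q^p)^k/k \ \in\ y\, [p]\, R^\times.
$$
Call the result $\sS$. It is invertible over $R'\lb z \rb$.

Modulo $z^{Kp}$, the matrix \eqref{e:lattice} and its inverse have poles at $\zeta$ of order bounded independently of $p$. Our changes vanish at $\zeta$ to order at least $p/2$. Hence $\sS$ spans the same lattice for large $p$. At $z = 0$ this lattice is the standard one, which proves (b).

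For (c), consider the denominators in \eqref{e:int}. The $m$-th cyclotomic polynomial is a unit of $R$ unless $m$ is a power of $p$. By Theorem \ref{t:adelic}(ii), poles at primitive $m$-th roots of unity occur only in orders $\ge m$. Since $Kp < p^2$, the coefficients of $I_t$ lie in $H_p \otimes R'$. So do those of $\sS^{-1} I_t$, and they are regular at $\zeta$.

For (a), note that $\xi/y$ and all elements of $R[1/[p]]$ have weight $\ge 0$. The leading terms of $\varpi$ and $\varpi h$ at $q = 1$ are $\epsilon u^{p - 1}$ and $p!\, u^p$. Passing from $S_{\tau_0 + x}(u)$ to $\varpi^G S'(\varpi h) \varpi^{-G}$ therefore multiplies the leading weight of each term by $p$. The terms involving $\tau_0$ have positive weight. Finally $\Gamma$ is the weight zero part of $\sS_0$, so it is $p$-integral by (b).
\end{proof}

\subsection{Passing to weight zero}

Curves with $c_1.\beta < 0$ can contribute terms of negative weight to $I_t$. The main point is that an integral input removes them.

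\begin{lemma} \label{l:input}
There is a $p$-integral input $t$ satisfying \eqref{e:low} such that $I_t$ and $v$ have weight $\ge 0$ and $\tau$ has weight $\ge 1$.
\end{lemma}

\begin{proof}
We use induction on the order. Let $K \le |\gamma| < Kp$, assume the statement in lower orders, and first take $t_\gamma = 0$. By Lemma \ref{l:zeta}(a), $\sS^{-1} I_t$ has weight $\ge 0$ in lower orders. Hence
$$
(I_t)_\gamma z^\gamma = \sS_0\, (\sS^{-1} I_t)_\gamma z^\gamma + (\text{terms of weight $\ge 0$}).
$$
Expand the left side in $y$ and take its part of negative weight. This is a Laurent polynomial with rational coefficients. It is $p$-integral by Lemma \ref{l:zeta}(b) and (c). It has at most a simple pole, because the last term of \eqref{e:tau} has weight $\ge 0$. By \eqref{e:t} it is cancelled by a $p$-integral polynomial $t_\gamma$. After this, \eqref{e:tau} gives the claims on $v_\gamma$ and $\tau_\gamma$.
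\end{proof}

\begin{proof}[Proof of Proposition \ref{p:frob}]
Take $t$ as in Lemma \ref{l:input}. Let $\tilde x$ be the weight one part of $\tau$, and let $\bar v$ be the weight zero part of $v$. The weight zero part of $I_t$ is $S_{\tilde x} \bar v$. Put
$$
Y = S_x(z^p;\, p!\, u^p)^{-1} (\epsilon u^{p - 1})^{-G}\, \Gamma^{-1}.
$$
The weight zero part of Lemma \ref{l:zeta}(c) says that $w = Y S_{\tilde x} \bar v$ has coefficients in $H_p[u^{\pm 1}]$. Define
$$
g\, \phi_i = (\p_{x_i} \tilde x) *_{\tilde x} \bar v + u \p_{x_i} \bar v, \qquad \Phi = Y S_{\tilde x}\, g.
$$
By \eqref{e:S} we have $S_{\tilde x}\, g\, \phi_i = u \p_{x_i} (S_{\tilde x} \bar v)$, and therefore
$$
\Phi\, \phi_i = u \p_{x_i} w + \epsilon^{-1} x_i^{p - 1} u^{1 - p}\, (\phi_i *)(z^p)\, w.
$$
So $\Phi$ is $p$-integral, and we truncate it at order $Kp$. The differentiation loses $|x_i|$ orders, which we make up for by starting with a larger $K$. Properties (1) and (2) are clear.

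The class $\Gamma$ has weight zero, so it commutes with $\theta + G - c_1/u$. Conjugation by $(\epsilon u^{p - 1})^{-G}$ turns this operator into
$$
\theta + pG - \frac{c_1}{\epsilon u^p} = p \Big( u' \p_{u'} + G - \frac{c_1}{u'} \Big), \qquad u' = p!\, u^p.
$$
Now (3) follows by applying \eqref{e:S} twice.
\end{proof}

\section{Restriction to an arc}

We now replace the variables $z$ by a single variable $T$. The connection in Proposition \ref{p:frob} depends on $p$, but its formal type at $u = 0$ does not. This is where the generic point is used. From now on $C$ denotes a constant independent of $K$ and $p$, which may be enlarged finitely many times.

\subsection{Choice of the arc}

Fix $\lambda$, $\ell$ and $\ba$ as in \eqref{e:ell}, and a general $e \in H[u]$. Let $k$ be a number field containing the roots of $b$, and put $\Lambda_k = \Lambda \otimes k$. Let $\chi$ be the characteristic polynomial of $U$, and let $\mu$ be the multiplicity of its root $\lambda$.

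Equation \eqref{e:ell} is linear, so we may take $\ell$ to be defined over the fraction field of $\Lambda_k[\lambda]$. The series $\ell(e)$ is killed by $\sum w_j(e) (\theta + \ba)^j$. This gives a recursion of finite length for its coefficients. The leading term of the recursion is a fixed scalar times $b(j + \ba)$, which is invertible for large $j$. One recovers $\ell$ from $\ell(e)$ by differentiating and dividing by $w_N(e)$. So there is a nonzero $f \in \Lambda_k$ such that the ring $\mathscr{B} = \Lambda_k[1/f][\lambda]$ has these properties:
\begin{itemize}
\item it is obtained from $\Lambda_k[1/f]$ by adjoining a root of a monic polynomial with invertible discriminant;
\item it contains the entries of all the $\ell_j$;
\item the leading coefficients of the nonzero $w_j(e)$, some entry of $\ell_0$, and $\chi^{(\mu)}(\lambda)$ are units in it.
\end{itemize}

Choose the order $|\gamma|$ so that $f$ has a unique monomial of lowest order. Then $f$ stays nonzero under $z^\gamma \mapsto T^{|\gamma|}$. After multiplying the order by an integer and enlarging $k$, this substitution extends to $\mathscr{B} \to k\lp T \rp$. Denote the images of $U$, $\lambda$, $\nabla_\lambda$ by $U^0$, $\lambda^0$, $\nabla^0$. Note that $\lambda^0 \in T k\lb T \rb$, since $U$ is nilpotent at $z = 0$. After rescaling $\ell$, the recursion gives
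\begin{equation} \label{e:growth}
\ord_T \ell_0 = 0, \qquad \ord_T \ell_j \ge -Cj.
\end{equation}
We only use primes $p$ that split completely in $k$, and we embed $k$ in $\Q_p$.

\subsection{A pair of lattices}

Statements (2) and (3) below are an integral version of Deligne's good lattices \cite[II.6]{De1}.

\begin{proposition} \label{p:arc}
There are $P_0, P_0' \in GL_N(k[T^{\pm 1}, u^{\pm 1}])$, whose inverses are polynomial in $u$, with
$$
\ord_u \det P_0 - \ord_u \det P_0' = \iota,
$$
and with the following property. For each $K$ and all large split primes $p$, there is an operator $\nabla^1 = \theta + B$ over $\Z_p[u^{\pm 1}]\lb T \rb$ such that, modulo $T^{Kp}$:
\begin{itemize}
\item[(1)] $\Phi \circ \nabla^1 \equiv \nabla^F \circ \Phi$, where
$$
\nabla^F = \theta + pG - \frac{(U^0 - \lambda^0)(T^p)}{\epsilon u^p},
$$
and $\Phi \in GL_N(\Z_p[u^{\pm 1}]\lb T \rb)$ has the constant term given in Proposition \ref{p:frob}(2).
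\item[(2)] $\nabla^1 \circ P \equiv P' \circ (A_0 \theta + A_1)$, where $A_0, A_1 \in T^{-C} \Mat_N(\Z_p[u]\lb T \rb)$, and $P P_0^{-1}$ and $P' P_0'^{-1}$ lie in $1 + T \Mat_N(\Z_p[u^{\pm 1}]\lb T \rb)$.
\item[(3)] $\det(A_1 - s A_0)|_{u = 0} \equiv c(T)\, b(s + o_N)$, where $c \in T^j \Z_p\lb T \rb^\times$ with $|j| \le C$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $K$ is arbitrary, we may assume it is large and prove the congruences modulo $T^{(K - C)p}$. In this proof, \emph{integral} means $p$-integral up to that order. At the end we truncate all series.

Take $\tilde x$ and $g$ from Proposition \ref{p:frob}, and consider the second arc $Q^\beta \mapsto T^{|\beta|}$, $x \mapsto \tilde x(T)$. It agrees with the first modulo $T^K$. By Hensel's lemma it extends to $\mathscr{B} \to k\lp T \rp$, sending $\lambda$ to some $\lambda^1 \equiv \lambda^0 \pmod{T^{K - C}}$. Put
$$
\nabla^1 = g^{-1} \big( \theta + G - (U_{\tilde x} - \lambda^1)/u \big) g.
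$$

\emph{Proof of (1).} By Proposition \ref{p:frob}(3), the operator $g^{-1}(\theta + G - U_{\tilde x}/u)g$ is integral. Its polar part is conjugate to $-U_{\tilde x}/u$. So the characteristic polynomial $\chi_1$ of $U_{\tilde x}$ is integral. Now $\lambda^1$ is a simple root of $\chi_1^{(\mu - 1)}$, and the leading term of $\chi_1^{(\mu)}(\lambda^1)$ does not depend on $p$. Newton's method, started from a fixed truncation of $\lambda^0$, shows that $\lambda^1$ is integral. Hence $\nabla^1$ is integral.

It follows that $(\lambda^1)^p \equiv \lambda^1(T^p) \equiv \lambda^0(T^p)$ modulo $(p, T^{(K - C)p})$. Multiply $\Phi$ by
$$
\exp \Big( \frac{\lambda^0(T^p)}{p!\, u^p} - \frac{\lambda^1}{u} \Big).
$$
This gives the intertwining relation in (1). Put $Z = \lambda^1/u$. By Wilson's theorem the factor equals $\exp(-Z - Z^p/p)$ times the exponential of an integral series divisible by $T^p$. The first agrees with an Artin--Hasse exponential modulo $T^{p^2}$. So both are integral.

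\emph{Proof of (2).} For $i = 0, 1$ define lattices over $k\lp T \rp\lb u \rb$ by
$$
L_i = \langle e, \nabla^i e, \ldots, (\nabla^i)^{N - 1} e \rangle, \qquad L_i' = L_i + \langle (\nabla^i)^N e \rangle.
$$
The inequalities $\ord_u w_j \ge o_j$ and Lemma \ref{l:b} are identities over $\mathscr{B}$, valid for every vector. Apply them to $ge$ on the second arc. Since $\nabla^1 \equiv \nabla^0$ modulo $T^{K - C}$, the minors attached to $(\nabla^1, e)$ have orders exactly $o_j$, and the indicial polynomial is $b$. In particular, $L_i$ and $L_i'$ have colengths $o_N$ and $o$ in the standard lattice.

Choose a triangular polynomial basis $P^\natural$ of $L_0$ with powers of $u$ on the diagonal. Write its columns, modulo $u^{o_N + 1}$, as linear combinations of the vectors $u^j (\nabla^0)^l e$. Truncate the coefficients at a fixed high power of $T$. Form the same combinations with $\nabla^1$, and discard the multiples of $u^{o_N + 1}$.

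We get a matrix $P$, polynomial in $u$, whose columns lie in $L_1$. It is integral, has a pole of order $\le C$ in $T$, and is $T$-adically close to $P^\natural$. Its determinant is divisible by $u^{o_N}$ and close to $u^{o_N}$. So $\det P \in u^{o_N}(1 + T k[u]\lb T \rb)$, the matrix $P$ is a basis of $L_1$, and $P^{-1}$ is integral.

Let $P_0$ be a fixed high truncation of $P^\natural$. Construct $P'$ and $P_0'$ from $L_0'$ and $L_1'$ in the same way. Since $L_1 \subset L_1'$ and $\nabla^1 L_1 \subset L_1'$, the matrices $A_0 = P'^{-1} P$ and $A_1 = P'^{-1} \nabla^1(P)$ contain no negative powers of $u$.

\emph{Proof of (3).} At $u = 0$, the matrix $A_1 - sA_0$ represents $\nabla^1 - s : L_1/uL_1 \to L_1'/uL_1'$. The source is the space of polynomials in $\nabla^1$ of degree $< N$. The target is the space of polynomials of degree $\le N$, modulo the line spanned by $b$. So the determinant is $c(T)\, b(s)$ with $c \ne 0$. By closeness to the case $i = 0$, the leading term of $c$ does not depend on $p$.

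Finally multiply $P$, $P'$, $P_0$, $P_0'$ by $u^{-o_N}$. This makes $P_0^{-1}$ and $P_0'^{-1}$ polynomial in $u$, and it replaces $b(s)$ by $b(s + o_N)$.
\end{proof}

\section{The dimension bound via an index computation} \label{s:index}

Assume that $a \notin \Q_{\ge 0}$. We will reach a contradiction. We tensor everything with the space $k^m$ on which $\ba$ acts, and keep the notation. This multiplies $N$, $\rho$ and $\iota$ by $m$, so \eqref{e:irr} still holds.

\subsection{A finite dimensional complex}

We choose a large integer $\kappa$, then $K$ large in terms of $\kappa$, and then $p$. The constant $C$ does not depend on $\kappa$. Let $\Omega$ be the completion of $\Q_p(T)$ for the Gauss norm with
$$
|p| = |T|^{\kappa p} < 1.
$$
It is discretely valued, so all the spaces below have orthonormal bases. We truncate the data of Proposition \ref{p:arc}, so that they are defined over $\Omega$. A quantity is \emph{negligible} if its norm is $\le |T|^{Kp/2}$. The nonzero determinants that occur below have norm $\ge |p|^{C\kappa}$, so negligible errors do not affect them.

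Let $W = \Omega\langle u^{\pm 1} \rangle^N$ be the space of Laurent series with coefficients tending to $0$, with the maximum norm. The matrix $\Phi$ is an isometry of $W$. Put
\begin{gather*}
D = \Phi^{-1} (\nabla^F - p\ba) \Phi, \qquad W_j = \Phi^{-1} \big( u^j\, \Omega\langle u^{-1} \rangle^N \big), \\
L = P\, \Omega\langle u \rangle^N, \qquad L' = P'\, \Omega\langle u \rangle^N.
\end{gather*}
The operator $D$ has norm $\le 1$ and preserves each $W_j$. On $W_j/W_{j - 1}$ it acts by $j + p(G - \ba)$. For $0 < j \le \kappa p$ this is an isometry if $p \nmid j$. If $p \mid j$ it is $p$ times an isometry, because $a \notin \Z_{\ge 0}$ and $p$ is large.

Denote by a bar the reduction of a unit ball, and let $\bar H$ be the space $\bar\Omega^N$. By Proposition \ref{p:arc},
\begin{gather*}
u^j \bar H[u^{-1}] \subset \bar W_j \subset u^{j + n(p - 1)} \bar H[u^{-1}], \\
\bar H[u] \subset \bar L, \bar L' \subset u^{-C} \bar H[u].
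\end{gather*}
Hence the unit balls of $u^j L$ and $W_{j - 1}$ add up to that of $W$. Also $u^j L$ is orthogonal to $W_{j - (n + 1)p}$. The same holds for $L'$.

Let $J = \kappa p$ and put
$$
V = L \cap W_J, \qquad V_0 = L \cap W_0, \qquad V_\infty = u^J L \cap W_J.
$$
Define $V'$, $V_0'$, $V_\infty'$ in the same way from $L'$. These spaces are finite dimensional, and $\dim V' - \dim V = \iota$. We have isometries
\begin{equation} \label{e:iso}
V/V_0 \cong W_J/W_0 \cong V'/V_0', \quad V/V_\infty \cong L/u^J L, \quad V'/V_\infty' \cong L'/u^J L'.
\end{equation}

Choose a projection $\pi : W \to W_J$ of norm one whose kernel lies in $u^J L'$. Define
$$
M = \pi \circ P' \circ \big( A_0 (\theta - p\ba) + A_1 \big) \circ P^{-1} : V \longrightarrow V'.
$$
By Proposition \ref{p:arc}, $M - D|_V$ is negligible. Let $v_1, \ldots, v_l$ be an orthonormal basis of $V$. Consider the alternating form on $V'$ given by
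$$
\omega(y_1, \ldots, y_\iota) = \det(Mv_1, \ldots, Mv_l, y_1, \ldots, y_\iota),
$$
computed in an orthonormal basis. Its norm is $\|\wedge^l M\|$.

\subsection{Two estimates}

The lower bound comes from the formal structure at $u = 0$.

\begin{lemma} \label{l:lower}
We have $\|\omega\| \ge |p|^{\rho\kappa + C}$.
\end{lemma}

\begin{proof}
The map $M$ sends $V_\infty$ into $V_\infty'$. The induced map $L/u^J L \to L'/u^J L'$ respects the filtrations by powers of $u$. By Proposition \ref{p:arc}(3), its determinant on the $j$-th graded piece has norm at least
$$
|T|^{C}\, |b(pa - j + o_N)|^m.
$$

Let $\varrho$ be a root of $b(s + o_N)$. For large $p$, the numbers $pa - j - \varrho$ with $j \ge 0$ are all nonzero. If $a$ is irrational, this is because $pa - \varrho \in \Z$ for at most one $p$. If $a$ is rational, it is because $a < 0$. \emph{This is the essential use of the assumption on $a$.}

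For $0 \le j < J$, exactly $\kappa$ of these numbers are divisible by $p$, and at most one is divisible by $p^2$. That one is an element of $k$ with bounded denominator, all of whose conjugates have absolute value $\le p^2$. So its $p$-adic valuation is $\le C$. Since $|T|^{CJ} = |p|^C$, the determinant on $V/V_\infty$ has norm $\ge |p|^{\rho\kappa + C}$.

The space $V_\infty$ embeds isometrically in $W_J/W_{J - (n + 1)p}$. On this quotient $D$ has norm $\le 1$ and determinant of norm $|p|^{N(n + 1)}$. So the top exterior power of $M|_{V_\infty}$ has norm $\ge |p|^{N(n + 1)}$. Multiplying the two bounds gives the lemma.
\end{proof}

The upper bound comes from the Frobenius structure.

\begin{lemma} \label{l:upper}
We have $\|\omega\| \le |p|^{(N - \iota + 1)\kappa}$.
\end{lemma}

\begin{proof}
Up to a negligible error, $M$ sends $V_0$ into $V_0'$ and induces $D$ on $W_J/W_0$. The determinant of $D$ there has norm $|p|^{N\kappa}$. Hence
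\begin{equation} \label{e:om0}
\| \omega|_{V_0'} \| \le |p|^{N\kappa}.
\end{equation}

The non-diagonal part of $\nabla^F$ lowers the degree in $u$ by exactly $p$. So the inverse of $D$ on $W_J/W_0$ has norm $\le |p|^{-\kappa}$. Let $\mathscr{A}$ be the space of functionals on $V'$ that vanish on $MV$. It has dimension $\iota$, since $M$ is injective by Lemma \ref{l:lower}. By \eqref{e:iso}, each unit vector of $V'$ is congruent modulo $MV$, up to a vector of norm $< 1$, to a vector of $V_0'$ of norm $\le |p|^{-\kappa}$. Therefore
\begin{equation} \label{e:nu}
\|\nu\| \le |p|^{-\kappa}\, \| \nu|_{V_0'} \| \qquad \text{for all $\nu \in \mathscr{A}$.}
\end{equation}

We now use $\ell$ to find one element of $\mathscr{A}$ for which nothing is lost in \eqref{e:nu}. For $w \in W$ write $\Phi w = \sum w_j u^j$ and put
$$
\nu_0(w) = \sum_{0 \le j < K} (p!)^j\, \ell_j(T^p)\, (w_{-pj}),
$$
where the $\ell_j$ are truncated at $T^K$. Equation \eqref{e:ell} reads
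$$
\ell_0 (U - \lambda) = 0, \qquad \ell_{j + 1} (U - \lambda) = \ell_j (G - \ba - j).
$$
So $\nu_0 \circ D$ vanishes apart from truncation errors. By \eqref{e:growth}, the $j$-th term of $\nu_0$ has norm $\le |T|^{(\kappa - C)jp}$. Hence $\nu_0 \circ D$ is negligible and $\|\nu_0\| \le 1$. The unit ball of $V_0'$ maps onto that of $W_0/W_{-1}$, and $\ell_0(T^p)$ has norm one. So $\|\nu_0|_{V_0'}\| = 1$.

The map $M$ has a left inverse of norm $\le \|\omega\|^{-1}$, and $\nu_0 \circ M$ is negligible. So we can correct $\nu_0$ by a functional of norm $< 1$ to get $\nu_1 \in \mathscr{A}$ with
$$
\|\nu_1\| = \|\nu_1|_{V_0'}\| = 1.
$$
Complete $\nu_1$ to a basis $\nu_1, \ldots, \nu_\iota$ of $\mathscr{A}$ whose restriction to $V_0'$ is orthonormal. Then $\omega = c\, \nu_1 \wedge \cdots \wedge \nu_\iota$ for a scalar $c$, and $|c| \le |p|^{N\kappa}$ by \eqref{e:om0}. Applying \eqref{e:nu} to $\nu_2, \ldots, \nu_\iota$ gives the bound.
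\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By the two lemmas and \eqref{e:irr},
$$
(\rho + 1)\kappa \le (N - \iota + 1)\kappa \le \rho\kappa + C.
$$
This fails for $\kappa > C$. Hence $a = \alpha + n/2 \in \Q_{\ge 0}$.
\end{proof}

\begin{remark}
Run the same argument with $a = -1$ and without $\ell$. It gives $N - \iota \le \rho$, so all slopes of $\nabla_\lambda$ are $0$ or $1$. Thus every eigenvalue carries an exponent, and $\delta_\lambda$ is a rational number. For the small quantum connection of a Fano manifold, this regularity and the rationality of the exponents are due to Chen \cite{Ch}.
\end{remark}

\section{An application to Fano complete intersections} \label{s:ci}

We first turn Theorem \ref{t:main} into a birational invariant (\S \ref{ss:bir}). We then compute it for complete intersections (\S \ref{ss:res}).

\subsection{A birational invariant} \label{ss:bir}

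Let $Y$ be the blow-up of $X$ along a connected submanifold $Z$ of codimension $c \ge 2$. Iritani \cite{Ir} constructs an extension of the Novikov rings, an invertible formal change of variables $H^*(Y) \to H^*(X) \oplus H^*(Z)^{c - 1}$, and an isomorphism
$$
\mathrm{QDM}(Y) \cong \mathrm{QDM}(X) \oplus \mathrm{QDM}(Z)^{\oplus (c - 1)}
$$
of quantum $D$-modules. The isomorphism is regular and invertible at $u = 0$. It preserves parity and commutes with the connection, including the $u$-direction. Iritani--Koto \cite{IK} prove in the same sense that $\mathrm{QDM}(X \times P^1) \cong \mathrm{QDM}(X)^{\oplus 2}$.

Each module in these formulas is taken at a generic point. Indeed, by the divisor and dimension axioms, a polynomial in the entries of $U$ has the form $\sum Q^\beta e^{\beta.x} f_\beta(x)$ with polynomials $f_\beta$. The substitution sends $Q^\beta$ to a monomial, and sends $x$ to a fixed series plus independent variables. The functions $e^{\beta.x}$ are linearly independent over the polynomials. So the part of lowest degree in the Novikov variables of $X$ stays nonzero. Thus the ring generated by the entries of $U$ is mapped injectively, and the exponents do not change.

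Different summands have different eigenvalues, since their $H^0$-coordinates are independent. So the list of the numbers $\delta_\lambda$ for $Y$ consists of the list for $X$ and $c - 1$ copies of the list for $Z$. The list for $X \times P^1$ consists of two copies of the list for $X$.

\begin{corollary} \label{c:bir}
For an $n$-fold $X$, let $e(X)$ be the number of eigenvalues $\lambda$ with $\delta_\lambda > n - 2$. Then $e(X)$ is a birational invariant. It is even if $X$ is birationally ruled.
\end{corollary}

\begin{proof}
By Theorem \ref{t:main} applied to $Z$, a blow-up does not change $e$. Now use weak factorization \cite{AKMW}.
\end{proof}

A simple eigenvalue has exponent $0$, because $G - n/2$ is skew-adjoint. In particular $e(P^n) = 0$ for $n \ge 2$.

\subsection{The residual summand} \label{ss:res}

\begin{proposition} \label{p:ci}
Let $X$ be a smooth Fano complete intersection with $n \ge 3$ and $r < d$. Then $U$ has exactly one multiple eigenvalue $\lambda$, and $\delta_\lambda \ge \sigma(X)$.
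\end{proposition}

\begin{proof}
Let $d_i \ge 2$ be the degrees. Write $H = H_a \oplus H_{pr}$ for the ambient and primitive parts, so $H_{pr} = 0$ for odd $n$. Let $k$ now be an algebraic closure of $\Q(Q)$, and let $\sO = k\lb x \rb$.

Suppose $n$ is even. Then $n \ge 4$, and $r < d$ excludes quadrics, cubics and intersections of two quadrics. So $n + 1 - r = \sum (d_i - 1) \ge 3$. Also $\dim H_{pr} \ge 3$, and the monodromy group is Zariski dense in $O(H_{pr})$ (\cite[4.4.1]{De2}, see also \cite{Hu}). Thus the Gromov--Witten potential is $O(H_{pr})$-invariant.

\emph{Step 1: the small connection.} Put $\lambda_0 = 0$ if $r > 1$, and $\lambda_0 = -Q \prod d_i!$ if $r = 1$. Let $\vartheta = Q\p_Q$. Twist the ambient quantum $D$-module at $x = 0$ by $e^{\lambda_0/u}$. By Givental's mirror theorem \cite{Gi1}, it then has the basis $(u\vartheta)^j 1$ for $0 \le j \le n$, and the relation
$$
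\vartheta^{n + 1} = Q u^{-r} \prod_i d_i \prod_{j = 1}^{d_i - 1} (d_i \vartheta + j).
$$
So on $H_a$ the operator $U|_{x = 0}$ has one Jordan block of size $n + 1 - r$ with eigenvalue $\lambda_0$, and $r$ further simple eigenvalues.

The equation has a formal solution $(u^r/Q)^{1/d}(1 + O(u^r/Q))$. By homogeneity this defines a functional $\ell$ at $x = 0$ as in \eqref{e:ell}, with $m = 1$ and $a = r/d$. We extend it by zero on $H_{pr}$. The corresponding exponent is $r/d - n/2 = -\sigma(X)/2$.

For even $n$, invariance shows that $U|_{x = 0}$ is a scalar on $H_{pr}$. It also shows that $\eta * \eta' = (\eta, \eta')\varsigma$ for $\eta, \eta' \in H_{pr}$, with $0 \ne \varsigma \in H_a$. Associativity gives $\varsigma * \varsigma = 0$. Hence the scalar is $\lambda_0$.

Over $\sO\lb u \rb$ the flat connection splits orthogonally according to the eigenvalues of $U|_{x = 0}$. This is the block-diagonalization of \cite[\S 3]{LLW}, in the general form given in \cite{HYZZ}. Let $\sN$ be the summand for $\lambda_0$, and let $\sN_0$ be its fibre at $x = 0$. The other summands have rank one. Parallel transport embeds $\sN$ in $\sN_0[1/u]\lb x \rb$, and so extends $\ell$ to $\sN$. It remains to prove the following.
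\begin{itemize}
\item[($*$)] The operator $U$ has a single eigenvalue $\lambda$ on $\sN/u\sN$, and the functional $\ell' = e^{-(\lambda - \lambda_0)/u} \ell$ maps $\sN$ into $\sO\lb u \rb$.
\end{itemize}

\emph{Step 2: ambient directions.} Restrict to $x \in H_a$ and to the ambient part of $\sN$. Write the connection in the direction $x_i$ as $\p_i + C_i/u + O(1)$. Since $U$ is cyclic modulo $u$, the $C_i$ are polynomials in $U$. Let $\lambda$ be the mean of the eigenvalues, and put $p_j = \tr (U - \lambda)^j$. We show that $p_j = 0$ by a differential equation, as in \cite{Cai}. Flatness gives
$$
\tr(C_i - \p_i \lambda) = 0, \qquad \p_i p_j = j \tr \big( (U - \lambda)^{j - 1} (C_i - \p_i \lambda) \big).
$$
So the ideal $(p_1, p_2, \ldots)$ is stable under all the $\p_i$. It vanishes at $x = 0$, hence it is zero. Thus $U - \lambda$ is nilpotent, and $C_i - \p_i \lambda$ is a multiple of it.

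Suppose that $\ell'$ is regular at $u = 0$ in degrees $< j$ in $x$. In those degrees the $u$-equation gives $\ell'(U - \lambda) = 0$ at $u = 0$. The equation
$$
u \p_i \ell' = \ell' \big( C_i - \p_i \lambda + O(u) \big)
$$
then shows that $\ell'$ is regular in degree $j$. This proves ($*$) on $H_a$, and finishes the proof for odd $n$.

\emph{Step 3: a potential for $\sN$.} Let $n$ be even. Write $\ell(w) = (\varsigma_0(-u), w(u))$ with $\varsigma_0 \in \sN_0$. The series $\ell(\varsigma_0)$ is even in $u$. By flatness it is a constant multiple of $u^{\sigma(X)}$. Since $n - 2 < \sigma(X) < n$, it vanishes.

We can therefore extend $\varsigma_0$ to a $k\lb u \rb$-basis of $\sN_0$ in which the pairing is constant, and whose $k$-span has the form $A = A_a \oplus H_{pr}$. Choose $1_A \in A_a$ with $(\varsigma_0, 1_A) = 1$. It generates $\sN_0/u\sN_0$ under quantum multiplication.

We use the standard construction of a Frobenius manifold from these data \cite{Ba, Gi2}. Let
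$$
\mathbf{J} = 1_A + t/u + \cdots
$$
be the unique element of $\sN$ in $1_A + u^{-1} A[u^{-1}]\lb x \rb$. The map $x \mapsto t \in A$ is a submersion, and $\sN$ is pulled back from the formal germ of $A$. It is spanned by the $u \p_a \mathbf{J}$ for $a \in A$. We have $u \p_a \p_b \mathbf{J} = \p_{a \circ b} \mathbf{J}$ for a commutative associative product $\circ$ with unit $1_A$. The product has a potential $F(t)$, which we take without terms of degree $< 3$.

Put $t_0 = (\varsigma_0, t)$. For $t \in A_a$, Step 2 gives $\ell(\mathbf{J}) = e^{t_0/u}$. Hence $dt_0$ is a character of $(A_a, \circ)$. By Step 2 this algebra is generated by one nilpotent element, and it has rank $\ge 3$. So $dt_0$ is its only character. Moreover $\varsigma_0$ spans the socle, which lies in $\mathfrak{m}^2$, where $\mathfrak{m} = \ker dt_0 \cap A_a$.

\emph{Step 4: primitive directions.} We use the symmetric reduction of the WDVV equations, due to Hu \cite{Hu}. Let $\xi \in H_{pr}$ be the primitive part of $t$. By invariance, $F$ depends on $\xi$ only through $s = (\xi, \xi)/2$. Put $\varphi = \p F/\p s$. Let $\eta, \eta' \in H_{pr}$ be orthogonal to $\xi$ and to each other, and let $a \in A_a$. Then
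$$
a \circ \eta = \varphi_a \eta, \quad \xi \circ \eta = 2s \varphi_s \eta, \quad \eta \circ \eta = (\eta, \eta) \operatorname{grad} \varphi, \quad \eta \circ \eta' = 0.
$$
With indices $a, b, c$ running over $A_a$, associativity gives
\begin{equation} \label{e:wdvv}
F_{ab}{}^{c} \varphi_c + 2s \varphi_{ab} \varphi_s = \varphi_a \varphi_b, \qquad \varphi^c \varphi_c + 2s \varphi_s^2 = 0.
\end{equation}
At $s = 0$ the first equation says that $d\varphi$ is a character of $A_a$. So $\psi = \varphi - t_0$ vanishes at $s = 0$. Suppose that $\psi = s^j f + O(s^{j + 1})$ with $j \ge 1$ and $f \ne 0$. Since $(\varsigma_0, \varsigma_0) = 0$, the second equation gives
\begin{equation} \label{e:order}
\p_{\varsigma_0} \psi = -j^2 f^2 s^{2j - 1} + O(s^{2j}).
\end{equation}
For $a, b \in \mathfrak{m}$ the first equation becomes
$$
F_{ab\varsigma_0} + F_{ab}{}^{c} \psi_c = \psi_a \psi_b - 2s \psi_{ab} \psi_s = O(s^{2j}).
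$$
The function $F_{ab\varsigma_0}$ vanishes at $s = 0$, and its $s$-derivative is $\p_a \p_b \p_{\varsigma_0} \psi$. So it is $O(s^{2j})$ by \eqref{e:order}. Also $F_{ab}{}^{c} = F_{ab}{}^{c}|_{s = 0} + O(s^{j + 1})$. Hence $\p_{a \circ b} \psi = O(s^{2j})$, where the product is taken at $s = 0$. As $\varsigma_0 \in \mathfrak{m}^2$, this contradicts \eqref{e:order}.

Thus $F = F|_{s = 0} + s t_0$. It follows that $\ker dt_0$ is a nilpotent ideal of $(A, \circ)$ for all $t$. So $U$ has a single eigenvalue on $\sN/u\sN$. The functions $\ell(\mathbf{J})$ and $e^{t_0/u}$ solve the same system with the same initial values, so they are equal. The $u$-equation then gives $t_0 = \lambda - \lambda_0$. This proves ($*$).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ci}]
Since $\sigma(X) > n - 2$, Proposition \ref{p:ci} gives $e(X) = 1$. So $X$ is not birationally ruled, by Corollary \ref{c:bir}. If $2r < d$, then $\sigma(X) > n - 1$. In that case $e(X \times P^1) = 2$, while $e(P^{n + 1}) = 0$.
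\end{proof}

\end{document}
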